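# The p-cells of a finite Weyl group in good characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the p-cells of a finite Weyl group coincide with its Kazhdan–Lusztig cells if and only if p is a good prime. For good p the two-sided cell orders also agree, and the cell modules are isomorphic. The proof constructs integral models of the simple module categories over Soergel bimodules and compares their two fibres by Burnside's orbit-counting lemma.

## 1. Introduction

Let $W$ be the Weyl group of a Cartan matrix of finite type, and let $\mathcal H$ be its Hecke algebra over $\mathbb Z[v^{\pm1}]$. Write $b_w$ for the Kazhdan–Lusztig (KL) basis and $c_w$ for the $p$-canonical basis [JW]. Both bases have structure constants in $\mathbb N[v^{\pm1}]$, and
$$c_w=\sum_y m_{y,w}b_y,\qquad m_{y,w}\in\mathbb N[v^{\pm1}],$$
where $(m_{y,w})$ is unitriangular for the Bruhat order. Write $x\le^p w$ if $c_x$ occurs in an element of $\mathcal Hc_w\mathcal H$. The equivalence classes of this preorder are the two-sided $p$-cells. Left and right $p$-cells are defined similarly. The case $p=0$ means the KL basis.

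The bad primes are $2$ in types $B,C,D$; $2,3$ in types $G_2,F_4,E_6,E_7$; and $2,3,5$ in type $E_8$. A prime is *good* for $W$ if it is bad for no irreducible factor.

### Previous results

Jensen [J1] proved that $p$-cells and KL cells coincide in type $A$. He also proved that KL left cells are *unions* of left $p$-cells in type $E_6$, and in types $B,C,F_4$ for $p>2$. He showed that this fails in type $C_3$ for $p=2$, suggested that it should hold for all good primes, and asked specifically about type $D$. In types $G_2$ and $F_4$ the two bases coincide for good $p$, by computation.

Later, Jensen [J2] proved that the two-sided orders agree in type $A$, and Jensen and Patimo [JP] established parabolic induction of $p$-cells.

The most recent progress I know of is due to Miemietz, Roth and Tubbenhauer [MRT]. They determine how two particular KL cells decompose into $p$-cells: the subregular cell in all types, and the submaximal cell in the classical types, $G_2$ and $F_4$.

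### New results

**Theorem A.** *For a finite Weyl group $W$ and a prime $p$, the following are equivalent.*

1. *$p$ is good for $W$.*
2. *The left (equivalently, right) $p$-cells are the KL left (right) cells.*
3. *The two-sided $p$-cells are the KL two-sided cells.*

**Theorem B.** *Let $p$ be good for $W$.*

1. *The two-sided preorders $\le^p$ and $\le^0$ coincide.*
2. *If $m_{y,w}\ne0$, then $y\le^0w$. Thus the two bases define the same two-sided cell ideals of $\mathcal H$.*
3. *The $p$-cell module and the KL cell module of any left cell are isomorphic $\mathcal H$-modules.*

For finite Weyl groups this proves Jensen's prediction, with equality in place of decomposition, and shows that the condition on $p$ is sharp for equality. We make no claim about the one-sided preorders or about infinite Coxeter groups.

The main step is to show that a Lusztig family of irreducible representations cannot split in good characteristic (§§3–5). The main external input is the characteristic-zero classification of Mackaay, Mazorchuk, Miemietz, Tubbenhauer and Zhang, stated as Theorem 5.1. Section 6 passes from families to cells, §7 treats the two-sided order, and §8 treats bad primes.

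Both bases are compatible with direct products and with passage to standard parabolic subgroups. We may therefore assume that $W$ is irreducible.

## 2. Positivity

Unless stated otherwise, we put $v=1$ and work in $\mathbb RW$. By positivity this does not change the cell preorders. Recall that all irreducible representations of $W$ are defined over $\mathbb Q$.

Fix $p\ge0$. A lower set $D$ for $\le^p$ spans a two-sided ideal $I_D$ of $\mathbb RW$. For a two-sided $p$-cell $J$, put $[J]=I_{\le J}/I_{<J}$. The *family* $F^p(J)$ is the set of irreducible constituents of the left module $[J]$.

Since $\mathbb RW$ is split semisimple, the families partition $\operatorname{Irr}W$, and
$$[J]\cong\bigoplus_{E\in F^p(J)}\operatorname{End}(E).\tag{2.1}$$
For $E\in F^p(J)$ we have $I_{\le J}E=E$, and $c_wE\neq0$ implies $w\ge^pJ$. The anti-involution $w\mapsto w^{-1}$ preserves every two-sided ideal and sends $c_w$ to $c_{w^{-1}}$. Hence $J^{-1}=J$.

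Put $\theta=\sum_wc_w$. A nonzero $W$-module with a chosen basis is *transitive* if every $c_w$ acts by a nonnegative matrix and $\theta$ acts by a strictly positive matrix. The cell module $[L]$ of a left $p$-cell $L$ is an example. The following lemma is essentially due to Kildetoft and Mazorchuk [KM].

**Lemma 2.1.**

(a) *A transitive module $M$ has a unique irreducible submodule $E(M)$ containing a nonzero nonnegative vector. It is generated by the Perron–Frobenius vector of $\theta$ and has multiplicity one in $M$. A nonzero homomorphism $M\to M'$ of transitive modules with nonnegative matrix restricts to an isomorphism $E(M)\to E(M')$.*

(b) *As a left module, $[J]=\bigoplus_{L\subset J}[L]$, the summands being spanned by the left cells. All $E([L])$ are isomorphic to one representation $E^p_J\in F^p(J)$. In particular, $J$ contains exactly $\dim E^p_J$ left cells.*

(c) *If $M$ is transitive, then $E(M)\cong E^p_J$ for a unique $J$, called the apex of $M$. We have $c_wM\ne0$ if and only if $w\ge^pJ$.*

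*Proof.* (a) Let $\xi$ be the Perron–Frobenius vector and $\lambda$ its eigenvalue. Since $\lambda$ is simple, $\xi$ lies in an irreducible summand of multiplicity one. A submodule containing a nonzero nonnegative vector $m$ contains $\lim_n(\theta/\lambda)^nm$, which is a positive multiple of $\xi$. Finally, a homomorphism as in the statement sends $\xi$ to a nonzero nonnegative vector.

(b) The operator $h\mapsto\theta h\theta$ on $[J]$ has a strictly positive matrix. Its Perron–Frobenius vector $\pi$ lies in one summand $\operatorname{End}(E_J^p)$ of (2.1). Left multiplication by $\theta$ commutes with this operator, so it has both a strictly positive right eigenvector, namely $\pi$, and a strictly positive left eigenvector. A nonnegative matrix with this property is a direct sum of irreducible blocks. Here the blocks are the left cells. The component of $\pi$ in $[L]$ is positive and generates an $E_J^p$-isotypic module, so $E([L])\cong E_J^p$.

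(c) Choose a left cell $L$ that is minimal among those not annihilating $M$. The map $[L]\to M$, $c_w\mapsto c_w\xi$, is nonzero and nonnegative. So $E(M)\cong E_J^p$, where $J\supset L$. If $c_wM\ne0$, then $c_w\xi\ne0$, and hence $w\ge^pJ$. The converse holds because, by positivity, the $w$ with $c_wM=0$ form a lower set. ∎

From now on $p$ is a prime. A module that is transitive for the KL basis is transitive for the $p$-canonical basis, and by (a) the submodule $E(M)$ is the same for both. We obtain an **injective** map $\phi$ from KL two-sided cells to two-sided $p$-cells, defined by
$$E^0_J\cong E^p_{\phi(J)}.$$
If $y$ lies in the KL cell $J$ and $m_{y,w}\neq0$, then $c_w$ acts nontrivially on the KL left cell modules of $J$. Therefore
$$y\in J,\quad m_{y,w}\ne0\quad\Longrightarrow\quad \phi(J)\le^pw.\tag{2.2}$$

## 3. Simple module categories

### 3.1. Coefficients and Hecke categories

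Fix an algebraically closed, spherically complete valued field $K\supset\mathbb Q_p$ of the cardinality of the continuum, with $|K^\times|=\mathbb R_{>0}$. The field $\Omega_p$ of [R, Ch. 3] is an example. We identify $K$ with $\mathbb C$ as an abstract field. Let $\mathbb O$ be its valuation ring, $\mathfrak m$ the maximal ideal, and $k$ the residue field, which is algebraically closed of characteristic $p$. Since $\mathbb O$ is henselian, idempotents lift in finite $\mathbb O$-algebras.

A *lattice* in a finite-dimensional $K$-space is a finitely generated spanning $\mathbb O$-submodule. Lattices are free. If a submodule $V$ lies between two lattices, then
$$V^+=\{x:\mathfrak mx\subset V\}\tag{3.1}$$
is a lattice. Indeed, $V^+$ is the closed unit ball of the norm $\|x\|=\inf\{|a|:x\in aV\}$. This norm has an orthogonal basis by spherical completeness [BGR, §2.4], and the basis can be normalised because $|K^\times|=\mathbb R_{>0}$.

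Take the diagrammatic Hecke category over $\mathbb Z_p$ [EW], for a root datum satisfying Demazure surjectivity. Forget the grading, allowing morphisms of all degrees, and divide by the ideal generated by the $W$-invariant polynomials of positive degree. Call the result $\mathcal C$, and put $\mathcal C_k=k\otimes\mathcal C$. We use the following standard properties [EW, JW].

* Morphism spaces of $\mathcal C$ are finitely generated over $\mathbb Z_p$.
* Every object is a direct sum of indecomposables $C_w$, $w\in W$. These remain indecomposable and pairwise non-isomorphic in $\mathcal C_k$. The split Grothendieck ring is $\mathbb ZW$, with $[C_w]=c_w$.
* Every object $X$ has a two-sided dual $X^*$, and $C_w^*\cong C_{w^{-1}}$.

The second property survives our modification because the ideal we divide by lies in the graded radical, and a finite-dimensional graded algebra with local degree-zero part is local.

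Let $\mathcal S$ be the category of ungraded Soergel bimodules over the coinvariant algebra, with coefficients in $K$. Its indecomposables $B_w$ have classes $b_w$. Extension of scalars gives a monoidal functor $\mathcal C\to\mathcal S$ that induces the identity of $\mathbb ZW$. In particular, $B_w$ is a summand of the image of $C_w$.

### 3.2. Modules

A *module* over one of these monoidal categories is a category $\mathcal N$ with a linear action, where $\mathcal N$ is equivalent to the finitely generated projective modules over a finite-dimensional algebra over $k$ or $K$. We write actions and tensor products by juxtaposition and suppress associators.

Let $\overline{\mathcal N}$ be the corresponding abelian category of all finite-dimensional modules. The action extends to $\overline{\mathcal N}$, and it is exact because of the adjunctions. Module functors extend to right exact module functors.

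Let $K_0(\mathcal N)$ and $G_0(\mathcal N)$ be the Grothendieck groups of $\mathcal N$ and $\overline{\mathcal N}$ with real coefficients. By adjunction they are dual $W$-modules, so they have the same constituents. The *rank* of $\mathcal N$ is $\dim K_0(\mathcal N)$. Its *Cartan matrix* is $(\dim\operatorname{Hom}(P,Q))$, indexed by the indecomposables.

A nonzero module is *simple* if it has no nonzero proper ideal stable under the action. In this case every object is a summand of some $XP$, for any fixed $P\ne0$. So $K_0(\mathcal N)$ is transitive, and we call its apex the apex of $\mathcal N$. These are the simple transitive 2-representations of Mazorchuk and Miemietz. A simple $\mathcal S$-module with apex $J$ is a simple $\mathcal C$-module with apex $\phi(J)$.

Let $\mathfrak r(\mathcal N)$ consist of the morphisms $f$ such that $Xf$ lies in the radical of $\mathcal N$ for every $X$. This is the largest stable ideal contained in the radical. It is nilpotent, and it vanishes if $\mathcal N$ is simple. A *submodule* is a full subcategory closed under sums, summands and the action.

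**Lemma 3.1.** *If $\mathfrak r(\mathcal N)=0$, then the minimal nonzero submodules of $\mathcal N$ are simple, and there are no nonzero morphisms between distinct ones.*

*Proof.* A nonzero stable ideal of a minimal submodule is not contained in the radical. It therefore contains the identity of an indecomposable, and by minimality it contains all identities. Distinct minimal submodules have no indecomposable in common, so every morphism between them lies in $\mathfrak r(\mathcal N)$. ∎

In the rest of this section the acting category is $\mathcal C_k$ or $\mathcal S$. In the second case, read $B_w,b_w,F^0$ for $C_w,c_w,F^p$.

For a two-sided cell $J$, let $\mathcal P_J$ be the additive category on the $C_w$ with $w\le J$, modulo the ideal generated by the $C_w$ with $w<J$. Put $\mathbf C_J=\mathcal P_J/\mathfrak r(\mathcal P_J)$. By Lemmas 2.1(b) and 3.1,
$$\mathbf C_J=\bigoplus_{L\subset J}\mathbf C_L,$$
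where $\mathbf C_L$ is simple with apex $J$ and $K_0(\mathbf C_L)=[L]$. The $\mathbf C_L$ are the usual cell 2-representations.

**Proposition 3.2.** *Let $\mathcal N$ be simple with apex $J$.*

(a) *For $w\in J$ and $T\in\overline{\mathcal N}$, the object $C_wT$ is projective.*

(b) *For a simple object $S\in\overline{\mathcal N}$, the rule $X\mapsto XS$ defines an indecomposable module functor $\Phi_S:\mathbf C_J\to\mathcal N$. Its extension to $\overline{\mathbf C_J}$ is exact. There is an object $T_0\in\overline{\mathbf C_J}$, independent of $S$, such that $\Phi_S(T_0)\cong S$.*

(c) *All constituents of $K_0(\mathcal N)$ lie in $F^p(J)$, and the Cartan matrix of $\mathcal N$ is nonsingular.*

Part (a) is due to Kildetoft, Mackaay, Mazorchuk and Zimmermann [KMMZ, Theorem 2]. We include a version of their Perron–Frobenius argument.

*Proof.* (a) Let $\delta$ be a strictly positive linear form on $K_0(\mathcal N)$ with $\delta\circ\theta=\lambda\delta$. Every morphism $f$ of $\mathcal N$ is isomorphic to $\mathrm{id}_Q\oplus f'$ with $f'$ radical, and $Q$ is unique up to isomorphism. Put $r(f)=\delta([Q])$. With $\Theta=\bigoplus_{w\in W}C_w$ we have
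$$r(\Theta f)=\lambda r(f)+r(\Theta f')\ge\lambda r(f).$$
Since $\mathfrak r(\mathcal N)=0$, equality holds only if $f'=0$.

Now let $f$ be a projective presentation of $T$. Define a linear form $\rho$ on $\mathbb RW$ by $\rho(c_w)=r(C_wf)$. It vanishes on $I_{<J}$ and satisfies $\rho(\theta c_w)\ge\lambda\rho(c_w)$.

The strictly positive vector $\pi\in[J]$ from Lemma 2.1 satisfies $\theta\pi=\lambda'\pi$ for some $\lambda'$. Acting on a positive vector of $K_0(\mathcal N)$ and applying $\delta$ shows that $\lambda'=\lambda$. Hence $\rho(\theta c_w)=\lambda\rho(c_w)$ for every $w\in J$. So the radical part of $C_wf$ is zero, and its cokernel $C_wT$ is projective.

(b) By (a), $X\mapsto XS$ is a module functor $\mathcal P_J\to\mathcal N$. Suppose that $f:X\to Y$ lies in $\mathfrak r(\mathcal P_J)$ and $fS\ne0$. The adjoint map $Y^*XS\to S$ is nonzero, hence onto. Consequently, for every $U\in\mathcal P_J$, the composite
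$$UY^*X\xrightarrow{UY^*f}UY^*Y\longrightarrow U$$
lies in $\mathfrak r(\mathcal P_J)$ and becomes surjective when applied to $S$. Iterating and using nilpotence gives $US=0$ for all $U$, a contradiction. Thus $\Phi_S$ is defined on $\mathbf C_J$.

Now put $X=\bigoplus_{w\in J}C_w$, so that $X^*\cong X$. The summands of the objects $XP$, $P\in\mathcal N$, form a nonzero submodule, which must be $\mathcal N$. By adjunction, $X$ annihilates no nonzero object of $\overline{\mathcal N}$. By (a) for the $\mathbf C_L$, every short exact sequence in $\overline{\mathbf C_J}$ splits after applying $X$. So $X$ annihilates the homology of the image of that sequence under $\Phi_S$. This proves exactness.

Put $U=X^*X$, with counit $\epsilon:U\to\mathbb 1$. The complex
$$UU\xrightarrow{U\epsilon-\epsilon U}U\xrightarrow{\epsilon}\mathbb 1\to0$$
becomes split exact after multiplication by $X$ on the left: this is the standard split coequaliser of an adjunction. Hence the complex becomes exact when applied to $S$. Let $T_0$ be the cokernel of $UU\to U$ in $\overline{\mathbf C_J}$. Then $\Phi_S(T_0)\cong S$ and $XT_0\cong X$.

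If $\Phi_S=\Psi_1\oplus\Psi_2$ as module functors, then one $\Psi_i$ annihilates $T_0$. It then annihilates the additive generator $X\cong XT_0$, so it is zero.

(c) By (b), $G_0(\mathcal N)$ is spanned by images of $W$-homomorphisms from $G_0(\mathbf C_J)$. This gives the first assertion, and hence $I_{\le J}G_0(\mathcal N)=G_0(\mathcal N)$. By (a), the left side is spanned by classes of projectives. So the Cartan map $K_0(\mathcal N)\to G_0(\mathcal N)$ is onto. ∎

## 4. Integral models

Let $\mathcal M$ be a $K$-linear $\mathcal C$-module. A *model* of $\mathcal M$ consists of:

* an $\mathbb O$-linear category $\mathcal M_{\mathbb O}$ with a $\mathcal C$-action, equivalent to the finitely generated projective modules over a finite free $\mathbb O$-algebra;
* a fully faithful module functor $K\otimes\mathcal M_{\mathbb O}\to\mathcal M$ such that every object of $\mathcal M$ is a summand of an object in the image.

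Put $\mathcal M_k=k\otimes\mathcal M_{\mathbb O}$. Lifting objects and extending scalars gives a nonnegative $W$-homomorphism
$$e:K_0(\mathcal M_k)\to K_0(\mathcal M)$$
that preserves the form $\dim\operatorname{Hom}$. In particular, **$e$ is injective if the Cartan matrix of $\mathcal M_k$ is nonsingular.**

**Theorem 4.1.** *Let $\mathcal M$ be a simple $K$-linear $\mathcal C$-module, and let a finite group $G$ act on it by module autoequivalences. Then $\mathcal M$ has a $G$-equivariant model whose reduction $\mathcal M_k$ is a simple $\mathcal C_k$-module.*

*Proof.* Let $\mathcal D$ be the rigid monoidal category of $G$-graded objects of $\mathcal C$. It acts on $\mathcal M$. Let $\Theta$ be the sum of its indecomposables. Fix $0\ne P\in\mathcal M$, and put $V(X,Y)=\operatorname{Hom}(XP,YP)$ for $X,Y\in\mathcal D$.

An *order* is a family of lattices $\Lambda(X,Y)\subset V(X,Y)$ that is closed under composition and the action of $\mathcal D$, and that contains $\alpha P$ for every morphism $\alpha$ of $\mathcal D$.

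*Step 1: orders exist.* For $f\in V(X,\mathbb 1)$ and $g\in V(Y,\mathbb 1)$, put $f\cdot g=f\circ Xg\in V(XY,\mathbb 1)$. Choose a basis $(u_i)$ of $V(\Theta,\mathbb 1)$. Let $\Lambda_0(X)$ be the $\mathbb O$-span of the morphisms $u_i\circ\alpha P$ with $\alpha:X\to\Theta$. It is a lattice in $V(X,\mathbb 1)$.

After multiplying all $u_i$ by a sufficiently small scalar, we have $u_i\cdot u_j\in\Lambda_0(\Theta\Theta)$ for all $i,j$. Then $\Lambda_0(X)\cdot\Lambda_0(Y)\subset\Lambda_0(XY)$. Let $\Lambda_1(X)$ be spanned by $\Lambda_0(X)$ and the $\alpha P$ with $\alpha:X\to\mathbb 1$. By naturality, $\Lambda_1$ is still closed under the product.

Define $\Lambda(X,Y)$ to be the lattice corresponding to $\Lambda_1(Y^*X)$ under adjunction. It consists of the composites $Yg\circ\alpha P$ with $\alpha:X\to YU$ and $g\in\Lambda_1(U)$. These include all $\alpha P$ and are closed under the action. They are closed under composition because
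$$(Y'g'\circ\alpha'P)\circ(Yg\circ\alpha P)=Y'(g'\cdot g)\circ(\alpha'U\circ\alpha)P.$$
So $\Lambda$ is an order.

*Step 2: maximal orders exist.* For an endomorphism $f$ of $Q\in\mathcal M$, let $\operatorname{tr}f$ be its trace on $\operatorname{Hom}(P,Q)$. Consider the morphisms $f:Q\to Q'$ such that $\operatorname{tr}(h\circ Uf)=0$ for all $U\in\mathcal D$ and all $h:UQ'\to UQ$. They form a stable ideal. This ideal does not contain $\mathrm{id}_P$, as $K$ has characteristic zero, so it is zero.

Thus the linear forms $f\mapsto\operatorname{tr}(h\circ Uf)$ with $h\in\Lambda(UY,UX)$ span $V(X,Y)^*$. They are integral on every order $\Lambda'\supset\Lambda$, since $h\circ Uf$ then preserves the lattice $\Lambda'(\mathbb 1,UX)$. Hence all $\Lambda'(X,Y)$ lie in one fixed lattice.

Given a chain of orders containing $\Lambda$, apply (3.1) to its union. The result is a family of lattices, and it is an order because $\mathfrak m^2=\mathfrak m$. By Zorn's lemma we may assume that $\Lambda$ is maximal.

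Regard $\Lambda$ as a category with the objects of $\mathcal D$. Its idempotent completion $\mathcal M'_{\mathbb O}$ is a $G$-equivariant model of $\mathcal M$ with additive generator $\Theta$.

*Step 3: $\mathfrak r(\mathcal M'_k)=0$.* Otherwise there is $f\in\Lambda(X,Y)$ whose reduction is a nonzero element of $\mathfrak r(\mathcal M'_k)$. Let $N$ be the $\mathcal D$-stable ideal of $\Lambda$ generated by $f$. It is the ordinary ideal generated by $\Theta f$, so its morphism spaces are finitely generated. Its reduction lies in the radical, because $G$ acts by equivalences.

Hence $N^n\subset\mathfrak m\Lambda$ for some $n\ge2$. By finite generation of $N^n(\Theta,\Theta)$, we have $N^n\subset a^n\Lambda$ for some $0\ne a\in\mathfrak m$. Then
$$\Lambda+a^{-1}N+\dots+a^{-(n-1)}N^{n-1}$$
is an order. It contains $a^{-1}f\notin\Lambda$, contradicting maximality.

*Step 4.* Suppose that $\mathcal M'_k$ has two distinct minimal submodules. Lift a nonzero object of each to $Q,Q'\in\mathcal M'_{\mathbb O}$. By Lemma 3.1 and freeness of morphism spaces, $\operatorname{Hom}(XQ,Q')=0$ for all $X\in\mathcal C$. This contradicts simplicity of $\mathcal M$.

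So there is a unique minimal submodule. It is simple by Lemma 3.1 and $G$-stable by uniqueness. Its preimage in $\mathcal M'_{\mathbb O}$ is the required model. ∎

By Lemma 2.1(a), $\mathcal M_k$ has the same apex as the $\mathcal C$-module $\mathcal M$.

## 5. Families do not split in good characteristic

### 5.1. The characteristic-zero input

Lusztig [L1] attaches a finite group $G_J$ to each KL two-sided cell $J$. It is an elementary abelian 2-group (possibly trivial), or $S_3$, $S_4$ or $S_5$. Every prime dividing $|G_J|$ is bad for $W$.

Three cells are called *exceptional*. Their families consist of two representations of dimension $512$ in type $E_7$, or of two representations of dimension $4096$ in type $E_8$.

**Theorem 5.1** ([MMMTZ], [BFO]). *Let $J$ be a non-exceptional KL two-sided cell. There is a $K$-linear biequivalence between the 2-category of simple $\mathcal S$-modules with apex $J$ and the 2-category of indecomposable finite semisimple module categories over $\operatorname{Rep}(G_J)$. For a suitable left cell $\Gamma_0\subset J$, it sends $\mathbf C_{\Gamma_0}$ to the regular module.*

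In both 2-categories, the 1-morphisms and 2-morphisms are module functors and their natural transformations. The statement is the ungraded form of [MMMTZ, Theorem 7.1], combined with the $\mathcal H$-reduction recalled in the introduction of that paper. It is formulated there using Lusztig's asymptotic category of $\Gamma_0\cap\Gamma_0^{-1}$. For suitable $\Gamma_0$ that category is $\operatorname{Rep}(G_J)$, by Bezrukavnikov, Finkelberg and Ostrik [BFO]; see also the classification section of [MMMTZ].

### 5.2. Crossed products

Let a finite group $H$ act on a module $\mathcal N$ by module autoequivalences. The *orbit category* has the objects of $\mathcal N$ and morphism spaces $\bigoplus_{h\in H}\operatorname{Hom}(P,hQ)$. Its idempotent completion $\mathcal N\rtimes H$ is again a module. Twisting composition by a 2-cocycle $\psi$ gives a module $\mathcal N\rtimes_\psi H$. Concretely, these are categories of projective modules over crossed product algebras.

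If $\mathcal M_{\mathbb O}$ is an equivariant model of $\mathcal M$, then $\mathcal M_{\mathbb O}\rtimes H$ is a model of $\mathcal M\rtimes H$ with reduction $\mathcal M_k\rtimes H$.

Suppose that $Z$ is cyclic of order invertible in the ground field. Its character group $\widehat Z$ acts on $\mathcal N\rtimes Z$ by rescaling the components of morphisms. Let $\Omega$ be the set of isomorphism classes of indecomposables of $\mathcal N$.

By Clifford theory, an indecomposable $y\in\Omega$ with stabiliser $Z_y$ splits in $\mathcal N\rtimes Z$ into $|Z_y|$ distinct indecomposables. The indecomposables of $\mathcal N\rtimes Z$ form the $\widehat Z$-set
$$\bigsqcup_{y\in\Omega/Z}\widehat{Z_y}.\tag{5.1}$$

**Lemma 5.2.** *In this situation, if $\mathcal N$ is simple with apex $J$, then $\mathcal N\rtimes Z$ is a direct sum of simple modules with apex $J$.*

*Proof.* Since $|Z|$ is invertible, a morphism of the orbit category is radical exactly when all its components are. So $\mathfrak r(\mathcal N\rtimes Z)=0$.

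The sum of the minimal submodules is $\widehat Z$-stable. By (5.1) it contains all summands of some $y\in\Omega$. By transitivity of $\mathcal N$, it is the whole category. Now apply Lemma 3.1. Each simple summand receives a nonzero module functor from $\mathcal N$, so it has apex $J$. ∎

**Proposition 5.3.** *Let $J$ be a non-exceptional KL two-sided cell, and put $G=G_J$. There is a simple $\mathcal S$-module $\mathcal M$ with apex $J$ and with an action of $G$, having the following properties. Here $\Omega$ is the set of indecomposables of $\mathcal M$.*

(a) *For each KL left cell $\Gamma\subset J$ there are a subgroup $H_\Gamma\le G$ and a 2-cocycle $\psi_\Gamma$ such that*
$$\mathbf C_\Gamma\simeq\mathcal M\rtimes_{\psi_\Gamma}H_\Gamma,\qquad \Omega\cong\bigsqcup_{\Gamma\subset J}G/H_\Gamma,\qquad H_{\Gamma_0}=G.$$
*In particular, $|\Omega/G|=\dim E^0_J$.*

(b) *Every $E\in F^0(J)$ occurs in $K_0(\mathcal M\rtimes Z)$ for some cyclic subgroup $Z\le G$.*

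*Proof.* (a) Let $\mathcal M$ correspond under Theorem 5.1 to the $\operatorname{Rep}(G)$-module $\operatorname{Vec}$ given by the forgetful functor. We transport the following standard facts [O; EGNO, Ch. 7] through the biequivalence.

* The module endofunctors of $\mathcal M$ form the monoidal category $\operatorname{Vec}_G$. This gives the action of $G$.
* The category of module functors $\mathbf C_\Gamma\to\mathcal M$ is semisimple, and $G$ permutes its simple objects transitively. For $\Gamma_0$ there is just one simple object.
* A simple such functor $\Psi$, with stabiliser $H_\Gamma$, has a left adjoint $\Psi'$. The monad $\Psi\Psi'$ is a twisted group algebra $K_{\psi_\Gamma}H_\Gamma$ in $\operatorname{Vec}_G$.

By adjunction, the full subcategory on the objects $\Psi'P$ is the twisted orbit category. Every object of $\mathbf C_\Gamma$ is a summand of such an object, by simplicity. Hence $\mathbf C_\Gamma\simeq\mathcal M\rtimes_{\psi_\Gamma}H_\Gamma$.

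Identify $\Omega$ with the set of simple objects of $\overline{\mathcal M}$. By Proposition 3.2(b), each $\Phi_S$ is indecomposable. It is therefore a simple module functor on a single $\mathbf C_\Gamma$ and zero on the others. Since $\Phi_{gS}\cong g\Phi_S$, this gives a $G$-map $\Omega\to\bigsqcup_\Gamma G/H_\Gamma$.

The map is injective because $\Phi_S(T_0)\cong S$. It meets every orbit, because each $B_w$ with $w\in J$ acts by a nonzero exact functor and so does not annihilate all simple objects. The last assertion of (a) is now Lemma 2.1(b).

(b) The representation $E$ occurs in some $K_0(\mathbf C_\Gamma)$. Put $H=H_\Gamma$. By (a), $\mathbf C_\Gamma$ is the category of projective modules over a crossed product $B=\bigoplus_{h\in H}B_h$.

For a subgroup $Z$, put $B_Z=\bigoplus_{h\in Z}B_h$. A $B$-module $T$ can be tensored with a representation of $H$, and
$$K[H/Z]\otimes T\cong B\otimes_{B_Z}T.$$
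By Artin's induction theorem, the trivial character of $H$ is a rational combination of the characters of the $K[H/Z]$ with $Z$ cyclic. The cocycle $\psi_\Gamma$ is a coboundary on each such $Z$. Thus $K_0(\mathbf C_\Gamma)$ is spanned by the images of the $W$-homomorphisms $K_0(\mathcal M\rtimes Z)\to K_0(\mathbf C_\Gamma)$ given by induction. ∎

### 5.3. The orbit count

**Theorem 5.4.** *Let $J$ be a KL two-sided cell. If $p\nmid|G_J|$, or if $J$ is exceptional, then $F^0(J)\subset F^p(\phi(J))$.*

*Proof.* First let $J$ be non-exceptional. Take $\mathcal M$, $G$ and $\Omega$ as in Proposition 5.3, and a $G$-equivariant model as in Theorem 4.1. Its reduction $\mathcal M_k$ is simple with apex $\phi(J)$. Let $\Omega_k$ be the $G$-set of indecomposables of $\mathcal M_k$.

Let $g\in G$ and $Z=\langle g\rangle$. By Lemma 5.2 and Proposition 3.2(c), the Cartan matrix of $\mathcal M_k\rtimes Z$ is nonsingular. Therefore
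$$e_Z:K_0(\mathcal M_k\rtimes Z)\to K_0(\mathcal M\rtimes Z)$$
is injective. It commutes with $W$ and with $\widehat Z=\operatorname{Hom}(Z,\mathbb O^\times)$.

By (5.1), the character $\chi\mapsto\chi(g)$ of $\widehat Z$ occurs once for each $Z$-orbit whose stabiliser is all of $Z$. Its multiplicities on the two sides are thus $|\Omega_k^g|$ and $|\Omega^g|$. Hence
$$|\Omega_k^g|\le|\Omega^g|\qquad\text{for all }g\in G.\tag{5.2}$$

On the other hand, the Perron–Frobenius vector of $K_0(\mathcal M_k)$ is $G$-invariant, and it generates a copy of $E^p_{\phi(J)}=E_J^0$. So
$$|\Omega_k/G|=\dim K_0(\mathcal M_k)^G\ge\dim E^0_J=|\Omega/G|.$$
By Burnside's lemma, the number of orbits is the average number of fixed points. Every inequality in (5.2) is therefore an equality.

A finite set with an action of a cyclic group is determined by its fixed-point numbers. Thus $\Omega_k\cong\Omega$ as $Z$-sets for every cyclic $Z\le G$, and (5.1) shows that $e_Z$ is bijective. By Proposition 3.2(c), all constituents of $K_0(\mathcal M\rtimes Z)$ lie in $F^p(\phi(J))$. Proposition 5.3(b) finishes this case.

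Now let $J$ be exceptional, and let $(H_w)$ be the standard basis of $\mathcal H$, normalised by $b_s=H_s+v$. Consider the ring automorphism given by $v\mapsto-v$ and $H_w\mapsto(-1)^{\ell(w)}H_w$. It sends $b_s$ to $-b_s$. Since $c_w$ is a summand of a product of $\ell(w)$ elements $b_s$, positivity shows that it sends $c_w$ to $(-1)^{\ell(w)}c_w$.

This automorphism therefore preserves every $p$-cell ideal, and so every $p$-family. It interchanges the two generic Hecke characters of an exceptional family [GP, §§9.2–9.3]. Both members of $F^0(J)$ thus lie in the $p$-family of $E^0_J$. ∎

## 6. From families to cells

### 6.1. Two-sided cells

**Proposition 6.1.** *The following are equivalent.*

(i) *$F^0(J)\subset F^p(\phi(J))$ for every KL two-sided cell $J$.*

(ii) *The two-sided $p$-cells are the KL two-sided cells.*

*If they hold, then $\phi(J)=J$ for all $J$, and for every lower set $D$ of $\le^p$,*
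$$\sum_{w\in D}\mathbb Z[v^{\pm1}]c_w=\sum_{w\in D}\mathbb Z[v^{\pm1}]b_w.\tag{6.1}$$
*In particular, $x\le^0w$ implies $x\le^pw$.*

*Proof.* Assume (i). Both kinds of families partition $\operatorname{Irr}W$, and $\phi$ is injective. So $\phi$ is bijective and $F^0(J)=F^p(\phi(J))$. By (2.1), $|J|=|\phi(J)|$.

For a lower set $D$ of $\le^p$, let $D^0$ be the union of the $J$ with $\phi(J)\subset D$. Then $|D^0|=|D|$. By (2.2), if $w\in D$ and $m_{y,w}\ne0$, then $y\in D^0$. Taking $y=w$ gives $D\subset D^0$, so $D=D^0$. Unitriangularity now gives (6.1). Comparing the lower sets $\{\le^p\phi(J)\}$ and $\{<^p\phi(J)\}$ gives $\phi(J)=J$.

Assume (ii). Then $\phi$ is a permutation of a finite poset, and $\phi(J)\le^pJ$ by (2.2). So $\phi$ is the identity. Again (2.2) gives (6.1). Hence the two versions of $[J]$ are isomorphic, which gives (i). ∎

### 6.2. Left cells

We use the following properties of Lusztig's asymptotic ring $\mathcal J$ [L3, Chs. 18 and 20]. It has a basis $(t_w)_{w\in W}$. Put $\mathbb L=\mathbb Z((v))$.

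* There is an isomorphism $\mathbb L\otimes\mathcal H\cong\mathbb L\otimes\mathcal J$. It identifies the KL cell module of a left cell $\Gamma$ with $(\mathbb L\otimes\mathcal J)t_d$, where $d\in\Gamma$ is the distinguished involution and $t_d$ is idempotent. (The matrix of Lusztig's homomorphism becomes congruent to the identity modulo $v$ after rescaling its rows by powers of $v$, so it is invertible over $\mathbb L$.)
* Let $\tau:\mathcal J\to\mathbb Z$ send $t_w$ to $1$ if $w$ is a distinguished involution, and to $0$ otherwise. Then $\tau=\sum_Ef_E^{-1}\chi_E$, where the $\chi_E$ are the irreducible characters of $\mathcal J$ and the $f_E$ are positive integers.

Write $[J]_v$, $[L]_v$ and $[\Gamma]_v$ for the cell modules over $\mathbb Z[v^{\pm1}]$. Let $V$ be a direct summand of the KL left module $[J]_v$. Then $\mathbb L\otimes V\cong(\mathbb L\otimes\mathcal J)\epsilon$ for an idempotent $\epsilon$. Define
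$$\tau(V)=\tau(\epsilon)=\sum_Ef_E^{-1}\chi_E(\epsilon)\in\mathbb L\cap\mathbb Q=\mathbb Z.$$
The numbers $\chi_E(\epsilon)$ are the multiplicities of the irreducibles in $V$ over $\mathbb Q((v))$. So $\tau(V)$ is well defined and additive. It is a positive integer if $V\ne0$, and it equals $1$ on every KL left cell module.

**Proposition 6.2.** *If the conditions of Proposition 6.1 hold, then the left $p$-cells are the KL left cells, and the corresponding cell modules are isomorphic over $\mathbb Z[v^{\pm1}]$.*

*Proof.* Fix a two-sided cell $J$. By (6.1) and Lemma 2.1(b), we have two decompositions of one left module:
$$[J]_v=\bigoplus_L[L]_v=\bigoplus_\Gamma[\Gamma]_v.$$
Here $L$ runs over the left $p$-cells in $J$, and $\Gamma$ over the KL left cells. Each decomposition has $n=\dim E$ terms, where $E=E_J^0=E_J^p$.

At $v=1$, the base change matrix $M$ has blocks $M_{\Gamma,L}:[L]\to[\Gamma]$, which are nonnegative homomorphisms. Each block acts on the unique copy of $E$ by a scalar $a_{\Gamma,L}$. By Lemma 2.1(a), $a_{\Gamma,L}=0$ if and only if $M_{\Gamma,L}=0$.

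Multiply the blocks by arbitrary scalars $z_{\Gamma,L}\in\mathbb C^\times$. The resulting homomorphism is still triangular for the Bruhat order, with nonzero diagonal, so it is invertible. Restricting to the $E$-isotypic part shows that the polynomial $\det(z_{\Gamma,L}a_{\Gamma,L})$ has no zero on the torus. It is therefore a monomial, and exactly one permutation contributes to it.

Number the cells so that this permutation is the identity. The nonzero off-diagonal entries then form an acyclic directed graph, since a cycle would give a second permutation. After renumbering, $M_{\Gamma_i,L_j}=0$ for $i>j$. By positivity this also holds before specialising $v$. Thus
$$V_i:=\bigoplus_{j\le i}[L_j]_v\ \subset\ V'_i:=\bigoplus_{j\le i}[\Gamma_j]_v.$$

The module $V_i$ is a direct summand of $[J]_v$, hence of $V_i'$. Moreover $i\le\tau(V_i)\le\tau(V_i')=i$. So $V_i=V_i'$. Unitriangularity gives $\bigcup_{j\le i}L_j=\bigcup_{j\le i}\Gamma_j$ for all $i$. Hence $L_i=\Gamma_i$ and $[L_i]_v\cong V_i/V_{i-1}\cong[\Gamma_i]_v$. ∎

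Theorem 5.4 and these two propositions prove (1)⇒(3)⇒(2) in Theorem A, and also Theorem B(3).

For (2)⇒(3), recall that KL two-sided equivalence is generated by left and right equivalence [L3]. So (2) implies that every KL two-sided cell lies in a two-sided $p$-cell. As $\phi$ is injective, there are at least as many two-sided $p$-cells as KL two-sided cells. The two partitions therefore agree.

## 7. The two-sided order

KL two-sided cells correspond bijectively to the special nilpotent orbits of the complex simple Lie algebra, by $J\mapsto\mathcal O_J$. We normalise the bijection so that the cell of the identity corresponds to the regular orbit. Then $\le^0$ is the closure order; see [G]. If $J$ contains a two-sided cell $J_I$ of a standard parabolic subgroup $W_I$, then $\mathcal O_J$ is induced from $\mathcal O_{J_I}$ [L1, LS].

Call an orbit *specially induced* if it is induced from a special orbit of a proper Levi subalgebra. Its cell then meets a proper standard parabolic subgroup. Nonzero Richardson orbits are specially induced.

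**Lemma 7.1.** *If $\mathcal O$ and $\mathcal O'$ are incomparable special orbits, then there is a specially induced orbit $\mathcal O''\ge\mathcal O$ with $\mathcal O'\not\le\mathcal O''$.*

*Proof.* We may assume that $\mathcal O$ is not specially induced. This disposes of type $A$, where every orbit is Richardson.

*Types $B,C,D$.* We use the partition descriptions in [CM, Chs. 6–7], and describe an orbit by the column lengths of its partition. An orbit is special if and only if each even column length (type $B$), or each odd column length (types $C,D$), has even multiplicity.

A special orbit with two columns of equal length $m$ is specially induced. Indeed, deleting those columns gives a special orbit of a smaller algebra $\mathfrak g'$, and we induce from $\mathfrak{gl}_m\times\mathfrak g'$. This includes both orbits attached to a very even partition.

So the columns $\gamma_1>\dots>\gamma_r$ of $\mathcal O$ are distinct. They are all odd in type $B$, and all even in types $C,D$. Since $\mathcal O'\not\le\mathcal O$, there is $j\le r$ such that the first $j$ columns of $\mathcal O'$ have total length less than $\gamma_1+\dots+\gamma_j$.

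Replace $\gamma_1,\dots,\gamma_j$ by $j$ columns of the same parity and the same total length, any two of which differ by at most $2$. Break up the remaining columns into columns of length $1$ in type $B$, or of length $2$ in types $C,D$. This gives a special orbit $\mathcal O_1\ge\mathcal O$. Also $\mathcal O'\not\le\mathcal O_1$, because the $j$-th partial sum is unchanged.

If $\mathcal O_1$ has a repeated column, take $\mathcal O''=\mathcal O_1$. Otherwise $j\le2$, and $\mathcal O_1$ has at most $j+1$ columns. In type $B$ the number of columns is odd.

If $j=1$, then $\mathcal O$ is zero, or has columns $(2n-2,2)$ in type $C_n$ or $D_n$. The latter is the smallest nonzero special orbit. Both are comparable with every special orbit, so this case does not occur.

If $j=2$, the columns of $\mathcal O_1$ are $(a+2,a,1)$ in type $B$, and $(a+2,a)$ or $(a+2,a,2)$ in types $C,D$. In type $C$, replace the first two columns by $(a+1,a+1)$ to obtain $\mathcal O''$. In types $B,D$ the partitions are
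$$(3,2^{a-1},1^2),\qquad(2^a,1^2),\qquad(3^2,2^{a-2},1^2).$$
These are Richardson for a Levi subalgebra of semisimple type $A_a$, so we take $\mathcal O''=\mathcal O_1$.

*Exceptional types.* We use the tables of induced orbits [S, dGE] and the closure diagrams [S; C, §13.4]. The special orbits that are neither rigid nor Richardson are listed below, and each is specially induced. Here "min" means the minimal nonzero orbit of the first factor.

| Type | Orbit | Induced from |
|---|---|---|
| $E_6$ | $A_2+A_1$ | $(D_5,\min)$ |
| $E_7$ | $A_2+A_1$ | $(E_6,\min)$ |
| $E_7$ | $A_3$ | $(D_6,\min)$ |
| $E_7$ | $A_3+A_2$ | $(D_5+A_1,\min)$ |
| $E_8$ | $A_3$ | $(E_7,\min)$ |
| $E_8$ | $A_3+A_2$ | $(D_7,\min)$ |
| $E_8$ | $A_4+A_1$ | $(E_6+A_1,\min)$ |
| $E_8$ | $D_5(a_1)$ | $(E_6,\min)$ |
| $E_8$ | $A_4+2A_1$ | $(D_7,(2^4,1^6))$ |
| $E_8$ | $D_5(a_1)+A_1$ | $(E_7,A_2+2A_1)$ |
| $E_8$ | $E_7(a_4)$ | $(D_5+A_1,\min)$ |

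The nonzero rigid special orbits are:

* in $F_4$: $\widetilde A_1$ and $A_1+\widetilde A_1$;
* in $E_6$: $A_1$;
* in $E_7$: $A_1$, $2A_1$ and $A_2+2A_1$;
* in $E_8$: $A_1$, $2A_1$, $A_2+A_1$, $A_2+2A_1$ and $D_4(a_1)+A_1$.

Each is comparable with every special orbit, with one exception: $\mathcal O=D_4(a_1)+A_1$ and $\mathcal O'=D_4$ in $E_8$. In that case the Richardson orbit $\mathcal O''=A_4$ has the required properties. ∎

*Proof of Theorem B(1) and B(2).* We use induction on the rank. A good prime for $W$ is good for every $W_I$. By Proposition 6.1, B(1) implies B(2), and it suffices to show that $J'\le^pJ$ implies $J'\le^0J$.

Suppose first that $J$ contains an element $w$ of a proper $W_I$. By induction, $c_w$ is a combination of elements $b_y$ with $y\le^0w$. If $x\le^pw$, then $c_x$ occurs in $\theta c_w\theta$. By positivity $b_x$ occurs there too, so $x\le^0w$.

In general, suppose that $J'\le^pJ$ but $J'\not\le^0J$. Since $J\le^0J'$ would imply $J\le^pJ'$, the two cells are incomparable for $\le^0$. Lemma 7.1 gives a cell $J''\ge^0J$ that meets a proper $W_I$ and satisfies $J'\not\le^0J''$. But $J'\le^pJ\le^pJ''$, contradicting the previous paragraph. ∎

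## 8. Bad primes

It remains to prove (3)⇒(1) in Theorem A. We need two lemmas.

**Lemma 8.1.** *Let $\mathcal N_{\mathbb O}$ be a model of $\mathcal N$ whose reduction is simple with apex $J$. If all constituents of $K_0(\mathcal N)$ lie in $F^p(J)$, then $e:K_0(\mathcal N_k)\to K_0(\mathcal N)$ is bijective.*

*Proof.* It is injective by Proposition 3.2(c).

Write $\mathcal N_{\mathbb O}$ as the projective modules over a finite free $\mathbb O$-algebra $A$. Regard arbitrary $A$-modules as functors on $\mathcal N_{\mathbb O}^{\mathrm{op}}$. The action on them is $(XT)(Q)=T(X^*Q)$, which commutes with base change.

Any $T\in\overline{\mathcal N}$ contains an $A$-stable lattice $T_{\mathbb O}$. For $w\in J$, the module $C_wT_{\mathbb O}$ is free of finite rank over $\mathbb O$, and its reduction is projective by Proposition 3.2(a). Lifting that projective and applying Nakayama's lemma shows that $C_wT_{\mathbb O}$ is projective over $A$.

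Thus $G_0(\mathcal N)=I_{\le J}G_0(\mathcal N)$ is spanned by classes of objects of $\mathcal N_{\mathbb O}$. So the rank of $\mathcal N_k$ is at least that of $\mathcal N$. ∎

The next proof adapts the classical minimal-support argument for skew group rings.

**Lemma 8.2.** *Let $\mathcal N$ be a simple $\mathcal C_k$-module with an action of a finite group $Z$. If $Z$ acts faithfully on the set of indecomposables, then $\mathcal N\rtimes Z$ is simple.*

*Proof.* Let $I$ be a nonzero stable ideal of the orbit category. For $T\subset Z$, let $I_T$ consist of the morphisms in $I$ whose components vanish outside $T$. Choose $T$ minimal with $I_T\ne0$.

For $z\in T$, the projections $I_T(P,Q)\to\operatorname{Hom}(P,zQ)$ are injective by minimality. Their images form a nonzero stable ideal of $\mathcal N$, so they are bijective. Hence $\dim\operatorname{Hom}(P,zQ)$ is independent of $z\in T$.

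The Cartan matrix is nonsingular, so all $z\in T$ induce the same permutation of the indecomposables. Thus $T=\{z\}$. Now $I$ contains the canonical isomorphism $zQ\to Q$ for every $Q$, so $I$ is the whole category. ∎

*Proof of (3)⇒(1).* Let $p$ be bad. In type $G_2$, Jensen's tables [J1, §3.4] show that (3) fails for $p=2,3$. In the other types, choose a non-exceptional cell $J$ as in the table below. The existence of these cells and the numbers in the last column are part of Lusztig's description of families and left cell representations [L1, L2].

| $p$ | Type | $G=G_J$ | Distinct left cell characters in $J$ |
|---|---|---|---|
| 2 | $B_n,C_n\ (n\ge2)$; $D_n\ (n\ge4)$; $F_4,E_6,E_7,E_8$ | $\mathbb Z/2$ | 2 |
| 3 | $E_6,E_7,E_8$ | $S_3$ | 3 |
| 3 | $F_4$ | $S_4$ | 5 |
| 5 | $E_8$ | $S_5$ | 7 |

Take $\mathcal M$ and $\Omega$ as in Proposition 5.3. Let $g\in G$ have order $p$, and put $Z=\langle g\rangle$. Then $\Omega^g\ne\varnothing$, because $H_{\Gamma_0}=G$.

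We claim that $g$ acts nontrivially on $\Omega$. Otherwise every $H_\Gamma$ contains the normal closure of $g$. This is $G$ in the first row and the alternating group in the other rows. The Schur multipliers of $\mathbb Z/2$, $A_3$, $S_3$ are trivial, and those of $A_4,S_4,A_5,S_5$ have order two. So in the four rows there are at most $1,2,4,4$ possibilities for the pair $(H_\Gamma,[\psi_\Gamma])$. This pair determines the character of $\Gamma$, contradicting the last column.

Now assume (3). By Proposition 6.1, $F^0(J)\subset F^p(\phi(J))$. By Lemma 5.2 and Proposition 3.2(c) over $K$, all constituents of $K_0(\mathcal M)$ and $K_0(\mathcal M\rtimes Z)$ lie in $F^0(J)$.

Choose an equivariant model of $\mathcal M$ as in Theorem 4.1, and let $\Omega_k$ be the set of indecomposables of its reduction. Lemma 8.1 gives $\mathbb R[\Omega_k]\cong\mathbb R[\Omega]$ as $Z$-modules. So $Z$ acts faithfully on $\Omega_k$, and $|\Omega_k/Z|=|\Omega/Z|$.

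By Lemma 8.2, $\mathcal M_k\rtimes Z$ is simple. It has apex $\phi(J)$, since it receives a nonzero module functor from $\mathcal M_k$. By Lemma 8.1 it has the same rank as $\mathcal M\rtimes Z$.

However, $kZ$ is local, so the indecomposables of $\mathcal M_k$ remain indecomposable in $\mathcal M_k\rtimes Z$. The latter therefore has rank $|\Omega/Z|$. By (5.1), $\mathcal M\rtimes Z$ has rank
$$|\Omega/Z|+(p-1)|\Omega^g|>|\Omega/Z|.$$
This contradiction completes the proof of Theorem A. ∎
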